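\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{MThm}{Theorem}
\renewcommand{\theMThm}{\Alph{MThm}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\G}{\mathbb G}
\newcommand{\Hn}{\mathbb H}
\newcommand{\bH}{\mathbf H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The Michael--Simon inequality in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Michael--Simon Sobolev inequality for $C^2$ hypersurfaces of Carnot groups. Characteristic points are allowed, the constant depends only on the group, and the curvature term is the tangential sub-Laplacian of the horizontal position vector. The inequality holds precisely when the first Heisenberg group is not a graded quotient of the group, and so it holds in $\Hn^n$ for all $n\ge2$. The main tool is a monotonicity formula for the mean logarithmic density of perimeter measure.
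\end{abstract}

\maketitle

\section{Introduction}

Analysis on minimal surfaces depends on inequalities whose constants are independent of the surface. In Euclidean space the basic example is the Sobolev inequality of Michael--Simon \cite{MS} and Allard \cite{Al}. It was preceded by the case of minimal graphs \cite{BDM}, and its sharp form for hypersurfaces is due to Brendle \cite{Br}. The classical proof passes through the monotonicity formula. In Carnot groups the theory of ambient inequalities is well advanced, and recent preprints \cite{CKL1,CKL2} even determine the isoperimetric constant of the Heisenberg groups. Much less is known on hypersurfaces.

First variation and integration by parts formulas were developed in \cite{DGN1,HP,Mo1}. In \cite{DGN2} the authors prove monotonicity for graphical strips in $\Hn^1$, about points of the center. Monotonicity for general hypersurfaces is described in \cite{GPV} as a major open problem. The work closest to ours is that of Montefalcone. In \cite{Mo3} he proves linear isoperimetric inequalities with the curvature term used below, multiplied by the radius of an enclosing ball. In \cite{Mo2} he obtains inequalities of Michael--Simon type from the generator of the dilations. The vertical part of that field leaves additional terms, which involve non-horizontal quantities and the size of the hypersurface. To our knowledge, the uniform horizontal inequality \eqref{MS} below was not known in any nonabelian Carnot group. We determine all the groups in which it holds. To state the result, we recall some definitions.

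\begin{Def}
A \textbf{Carnot group} $\G$ is a connected, simply connected Lie group whose Lie algebra splits as $V_1\oplus\dots\oplus V_s$, with $[V_1,V_\ell]=V_{\ell+1}$, $V_s\neq0$ and $V_{s+1}=0$. Its homogeneous dimension is $Q=\sum\ell\dim V_\ell$. Following \cite{LNPV}, we call $\G$ \textbf{hypergenerated} if $[W,W]=V_2$ for every hyperplane $W\subset V_1$.
\end{Def}

We assume $s\geq 2$ and fix a left-invariant Riemannian metric for which the layers are orthogonal. Let $\Sigma$ be an immersed $C^2$ hypersurface without boundary, not necessarily complete. Write $N$ for a local unit normal and $N_0$ for its projection to $V_1$. The perimeter measure is $\sigma=|N_0|\,dV_\Sigma$. Off the characteristic set $C(\Sigma)=\{N_0=0\}$, put
\[
\nu=N_0/|N_0|,\qquad P=I-\nu\otimes\nu,\qquad \nabla^\Sigma f=P\nabla f,\qquad H=\dv\nu ,
\]
where $\nabla$ is the horizontal gradient.

\begin{Def}
The \textbf{horizontal mean curvature vector} $\bH\in V_1$ is given by
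\[
\ip{\bH}{X}=-H\ip{\nu}{X}+|N_0|^{-1}\ip{N}{[X,\nu]},\qquad X\in V_1,
\]
with the bracket taken in the Lie algebra.
\end{Def}

As in Euclidean space, $\bH$ is obtained by applying $\dv_\sigma\nabla^\Sigma$ to the (horizontal) position vector; see \eqref{div}. Our main result is the following.

\begin{MThm}\label{A}
If $\G$ is hypergenerated, there is a constant $C=C(\G)$ such that
\begin{equation}\label{MS}
\Big(\int_\Sigma|f|^{\frac{Q-1}{Q-2}}\,d\sigma\Big)^{\frac{Q-2}{Q-1}}\le C\int_\Sigma\big(|\nabla^\Sigma f|+|f|\,|\bH|\big)\,d\sigma
\end{equation}
for every immersed $C^2$ hypersurface $\Sigma$ and every compactly supported Lipschitz function $f$ on $\Sigma$. If $\G$ is not hypergenerated, there is no such constant.
\end{MThm}

We deduce this from a monotonicity formula that holds after averaging over the center. Here $\delta_r$ denotes dilation.

\begin{MThm}\label{B}
If $\G$ is hypergenerated, there are a constant $C$ and a smooth positive kernel $\Psi$ of polynomial decay with the following property. For $\Sigma$ and $f\ge0$ as above, let $\mu$ be the image of $f\sigma$ in $\G$ and set
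\[
\Theta(x,r)=r^{1-Q}\int\Psi\big(\delta_{1/r}(x^{-1}x')\big)\,d\mu(x').
\]
Then for all $0<r<R$,
\[
\int\log\frac{\Theta(x,r)}{\Theta(x,R)}\,d\mu(x)\le C\int_\Sigma\big(f+R|\nabla^\Sigma f|+Rf|\bH|\big)\,d\sigma .
\]
\end{MThm}

The point is that the right side does not depend on $r$. For graphs in the Heisenberg groups the vector $\bH$ can be replaced by the scalar $H$, which gives an analogue of the inequality of \cite{BDM}.

\begin{MThm}\label{C}
Let $n\ge2$ and let $\Sigma\subset\Hn^n$ be a $C^2$ graph $t=u(z)$ over an open subset of $\mathbb R^{2n}$. Then for all compactly supported Lipschitz $f$,
\[
\Big(\int_\Sigma|f|^{\frac{2n+1}{2n}}\,d\sigma\Big)^{\frac{2n}{2n+1}}\le C_n\int_\Sigma\big(|\nabla^\Sigma f|+|f|\,|H|\big)\,d\sigma .
\]
In particular, all minimal graphs satisfy a Sobolev inequality with the same constant.
\end{MThm}

We do not claim monotonicity at an individual center, and we do not know whether $\bH$ can be replaced by $H$ for arbitrary hypersurfaces.

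Our starting point is the paper of Hladky and Pauls \cite{HP}. They carry the first variation across the characteristic set, and apply it to the dilations to obtain a Minkowski formula. They also observe that bracket generation by the tangential horizontal fields has a stabilizing effect. We localize the Minkowski formula using horizontal variations only (Section 4). This leaves an error made of vertical derivatives of $\mu$. Tangential bracket generation bounds such derivatives by the oscillation of $P$ (Section 5). That oscillation is only square summable over the scales. We therefore choose the variation so that the error, once averaged over the center, is quadratic (Section 6).

Three ingredients have Euclidean precedents. Freezing an averaged projection to get invariance along its range is used for anisotropic varifolds in \cite{DDG}. Our oscillation coefficients resemble those of Tolsa \cite{To}. Controlling the logarithm of a density by a square function is familiar from \cite{FKP}. No result of these three papers is needed below.

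\section{Notation and conventions}

\begin{enumerate}
\item[(A)] We use exponential coordinates $x=(z,t,y)\in V_1\times V_2\times(V_3\oplus\dots\oplus V_s)$, with $y$ absent if $s=2$. Haar measure is $dx$. The Carnot--Carath\'eodory distance is $d$, its balls are $B(x,r)$, and $|x|=d(0,x)$. We put
\[
D=Q-1,\qquad p=Q+2s+2 .
\]
\item[(B)] $X_1,\dots,X_m$ is an orthonormal basis of $V_1$, and $X_I$ is a word of length $|I|$ in these fields. The \emph{vertical} vectors $Z_\alpha\in V_{\deg\alpha}$ form an orthonormal basis of $V_2\oplus\dots\oplus V_s$. Lie algebra elements act as left-invariant fields, and $Z^R$ is the right-invariant field of $Z$. Coordinate derivatives are $\partial_i,\partial_\alpha$.
\item[(C)] For a function $K$ and a measure $\theta$ we write, with no normalizing factor,
\[
K_r*\theta(x)=\int K\big(\delta_{1/r}(x^{-1}x')\big)\,d\theta(x').
\]
\item[(D)] Constants, including those implicit in $\lesssim$ and $\approx$, depend only on $\G$ and on auxiliary functions that are fixed in terms of $\G$.
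\end{enumerate}

For $Z\in V_\ell$ we have
\begin{equation}\label{LR}
Z(K_r*\theta)=-r^{-\ell}(Z^RK)_r*\theta,\qquad Z^RK=ZK+\sum_{\deg\alpha>\ell}Z_\alpha(q_\alpha K).
\end{equation}
Moreover, each of $ZK$ and $Z^RK$ has the form
\begin{equation}\label{coord}
\partial_ZK+\sum_{\deg\alpha>\ell}\partial_\alpha(q_\alpha K).
\end{equation}
In each occurrence $q_\alpha$ is some homogeneous polynomial of degree $\deg\alpha-\ell$. It is therefore annihilated by $Z_\alpha$ and $\partial_\alpha$, which is why it may be placed inside the derivative.

\section{Carnot groups and hypersurfaces}

Let $\cP$ be the compact convex set of symmetric endomorphisms $A$ of $V_1$ with $0\le A\le I$ and trace $m-1$. It contains the projections onto hyperplanes.

\begin{Lem}\label{alg}
If $\G$ is hypergenerated, there are smooth functions $c$ near $\cP$ such that for all $A\in\cP$,
\[
Z_\alpha=\begin{cases}\sum_{i,j} c_\alpha^{ij}(A)\,[AX_i,AX_j],&\deg\alpha=2,\\[2pt]
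\sum_{j,\ \deg\beta=\deg\alpha-1} c_\alpha^{j\beta}(A)\,[AX_j,Z_\beta],&\deg\alpha\ge3.\end{cases}
\]
\end{Lem}

\begin{proof}
The range of $A$ contains a hyperplane $W$. Put $W_1=W$ and $W_\ell=V_\ell$ for $\ell\ge2$. We claim that $V_\ell=[W,W_{\ell-1}]$. For $\ell=2$ this is the hypothesis. If it holds for $\ell$, the Jacobi identity gives
\[
V_{\ell+1}\subset[V_2,W_{\ell-1}]+[W,V_\ell]=[[W,W],W_{\ell-1}]+[W,V_\ell]\subset[W,V_\ell].
\]
Hence the linear map $S_A$ taking the coefficients to the displayed sum is onto $V_{\deg\alpha}$. Its right inverse $S_A^*(S_AS_A^*)^{-1}$ is smooth in $A$.
\end{proof}

Next we recall the integration by parts formula of \cite{DGN1,HP,Mo1}. Let $\phi$ be a local $C^2$ defining function for $\Sigma\setminus C(\Sigma)$. By the coarea formula, a $C^1$ field $Y$ tangent to the level sets of $\phi$ has $\dv_\sigma Y=|\nabla\phi|^{-1}\dv(|\nabla\phi|Y)$. For $X\in V_1$ we have $|\nabla\phi|PX=|\nabla\phi|X-(X\phi)\nu$, so
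\begin{equation}\label{div}
\dv_\sigma(PX)=\frac{\sum_j\nu_j[X,X_j]\phi-H\,X\phi}{|\nabla\phi|}=\ip{\bH}{X}.
\end{equation}
Note that $PX=\nabla^\Sigma\ip zX$, and that $|N_0||\bH|$ is locally bounded on $\Sigma$.

As in \cite[Section 5]{HP}, we cut out the characteristic set using the fact that $|N_0|$ is locally Lipschitz. Let $\chi_\epsilon=\min\{1,(|N_0|/\epsilon-1)_+\}$. As $\epsilon\to0$ these functions increase to $1$ $\sigma$-almost everywhere, and for compact $E\subset\Sigma$,
\begin{equation}\label{cut}
\int_E|\nabla^\Sigma\chi_\epsilon|\,d\sigma\le C(E,\Sigma)\,V_\Sigma\big(E\cap\{0<|N_0|\le2\epsilon\}\big)\longrightarrow0 .
\end{equation}

\begin{Def}
Let $\mu\ne0$ and $\eta$ be finite compactly supported measures on $\G$, and let $\Pi\colon\G\to\cP$ be Borel. The triple $(\mu,\Pi,\eta)$ is \textbf{admissible} if
\begin{equation}\label{FV}
\Big|\int\Pi\nabla\varphi\,d\mu\Big|\le\int|\varphi|\,d\eta\qquad\text{for all }\varphi\in C^\infty(\G).
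\end{equation}
\end{Def}

\begin{Lem}\label{adm}
Let $f\ge0$ be Lipschitz, compactly supported and not $\sigma$-almost everywhere zero on $\Sigma$. Let $\mu$, $\Pi\mu$ and $\eta$ be the images in $\G$ of $f\sigma$, $fP\sigma$ and $(|\nabla^\Sigma f|+f|\bH|)\sigma$. Then $(\mu,\Pi,\eta)$ is admissible.
\end{Lem}

\begin{proof}
The map $\Pi$ takes values in $\cP$ by convexity. For \eqref{FV}, integrate $\dv_\sigma(\varphi f\chi_\epsilon PX)$, use \eqref{div}, and let $\epsilon\to0$ using \eqref{cut}.
\end{proof}

In Sections 4--6 and the appendix, $\G$ is hypergenerated and $(\mu,\Pi,\eta)$ is an arbitrary admissible triple.

\section{A local Minkowski formula}

Fix smooth compactly supported functions $g,\kappa$ on $[0,\infty)$ with $g''\ge0$, $g'(0)<0$, $\kappa\ge0$ and $\kappa(0)>0$. We always evaluate $g$ and its derivatives at $|z|^2/2$, and $\kappa$ at $(|t|^2+|y|^2)/2$. Put
\[
\Phi=g\kappa,\qquad\psi=-g'\kappa\ge0,
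\]
and take the supports so small that $\Phi$ is supported in $B(0,1)$.

\begin{Lem}\label{Mink}
For $\rho>0$,
\[
\rho\,\partial_\rho\big(\rho^{-D}\psi_\rho*\mu(x)\big)\ge\rho^{-D}\big(e_\rho(x)-C\rho\,\eta(B(x,\rho))\big),
\]
where $e_\rho$ is a finite sum of terms
\begin{equation}\label{err}
\rho^4Z_\alpha Z_\beta h\quad(\deg\alpha=\deg\beta=2)\qquad\text{and}\qquad\rho^{\deg\alpha}Z_\alpha h\quad(\deg\alpha\ge3).
\end{equation}
In each term $h=K_\rho*(\Pi_{ij}\mu)$, with $K\in C_c^\infty(\G)$ independent of $\rho$ and of the triple.
\end{Lem}

\begin{proof}
Write $\equiv$ for equality modulo sums of functions $\partial_\alpha\partial_\beta K$ with $\deg\alpha=\deg\beta=2$ and $\partial_\alpha K$ with $\deg\alpha\ge3$, where $K\in C_c^\infty$. Let $\mathcal X$ be the generator of the dilations. For $\deg\alpha=2$, the function $t_\alpha\kappa$ is the $\partial_\alpha$ derivative of a compactly supported function of $(t,y)$. Thus $\partial_\alpha(t_\alpha\psi)\equiv0$, and
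\[
\mathcal X\psi\equiv-|z|^2g''\kappa-(Q-m)\psi .
\]

Let $B_i=\frac12\ip{[z,X_i]}{\nabla_t}$, so that $X_iK\equiv(\partial_i+B_i)K$. We use the horizontal variation with components
\[
Y_j=-(\partial_j-B_j)\Phi .
\]
We have $B_iB_j\Phi\equiv0$, and the commutator $[\partial_i,B_j]$ is skew in $i,j$. The mixed terms therefore cancel on symmetrizing:
\[
\tfrac12(X_iY_j+X_jY_i)\equiv-\partial_i\partial_j\Phi=\delta_{ij}\psi-z_iz_jg''\kappa .
\]
Every $A\in\cP$ has trace $m-1=D-(Q-m)$. So there are fixed functions $v_{ij}\equiv0$ such that, for all $A\in\cP$,
\[
-(D\psi+\mathcal X\psi)=\ip{(I-A)z}{z}\,g''\kappa-\sum A_{ij}X_iY_j+\sum A_{ij}v_{ij}.
\]

Evaluate this at $\delta_{1/\rho}(x^{-1}x')$ with $A=\Pi(x')$ and integrate against $\rho^{-D}d\mu(x')$. The left side gives the derivative in the statement. On the right, the first term is nonnegative and the second is estimated by \eqref{FV}. The third gives $e_\rho=\sum(v_{ij})_\rho*(\Pi_{ij}\mu)$.

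By \eqref{coord} and descending induction on the degree, $\partial_\alpha K$ with $\deg\alpha\ge3$ is a sum of terms $Z^R_\beta K'$ with $\deg\beta\ge3$. If $\deg\alpha=\deg\beta=2$, then $\partial_\alpha\partial_\beta K$ equals $Z_\alpha^RZ_\beta^RK$ plus such terms. The first identity of \eqref{LR} now gives \eqref{err}.
\end{proof}

It is essential that \eqref{err} contains no term of first order in the second layer. The radial variation $Y_j=z_j\psi$ would produce one.

\section{Oscillation and almost invariance}

Since $\mu$ need not be doubling, we work with kernels of polynomial decay. Define
\[
\Psi(x)=\int_1^\infty\lambda^{-p}\,\psi(\delta_{1/\lambda}x)\,\frac{d\lambda}\lambda .
\]
This is the kernel of Theorem \ref{B}. It satisfies $\Psi\approx(1+|x|)^{-p}$, and each of its iterated left- and right-invariant derivatives is $O((1+|x|)^{-p})$. The same bounds hold for $\mathcal X\Psi=\psi-p\Psi$. Put
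\begin{gather*}
k_r(x,x')=\Big(1+\frac{d(x,x')}r\Big)^{-p},\qquad M_r(x)=\int k_r(x,\cdot)\,d\mu,\qquad M^\eta_r(x)=\int k_r(x,\cdot)\,d\eta,\\
u_r=\Psi_r*\mu\approx M_r,\qquad\Pi_r=u_r^{-1}\,\Psi_r*(\Pi\mu).
\end{gather*}
The map $\Pi_r$ is smooth and takes values in $\cP$.

\begin{Def}
Let $\cT_j(x,r)$ be the set of smooth $\varphi$ with $r^{|I|}|X_I\varphi|\le k_r(x,\cdot)$ for $0\le|I|\le j$. The \textbf{oscillation coefficients} are
\[
\gamma_r(x)=\frac1{M_r(x)}\sup_{\varphi\in\cT_1(x,r)}\Big|\int(\Pi-\Pi_r(x))\,\varphi\,d\mu\Big|,\qquad
\omega_r=\min\Big\{1,\ \gamma_r+\frac{rM_r^\eta}{M_r}\Big\}.
\]
We also set
\[
\|F\|_r^2=r^{-Q}\int F^2M_r\,dx,\qquad\varepsilon(r)=\|\omega_r\|_r .
\]
\end{Def}

Since $\gamma_r\lesssim1$, we have $\gamma_r\lesssim\omega_r$. For fixed $(x,r)$ and $A=\Pi_r(x)$, write
\[
\Pi_{r'}(x')-A=u_{r'}(x')^{-1}\,\Psi_{r'}*\big((\Pi-A)\mu\big)(x').
\]
Differentiating at $(x',r')=(x,r)$ gives
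\begin{equation}\label{dPi}
r^{|I|}|X_I\Pi_r|\le C_I\,\omega_r\quad(|I|\ge1),\qquad|r\partial_r\Pi_r|\lesssim\omega_r .
\end{equation}
The same formula gives $|\Pi_{r'}(x')-A|\lesssim\gamma_r(x)$ when $r'\approx r$ and $d(x,x')\lesssim r$. Consequently each of $M$, $M^\eta$, $\gamma$ and $\omega$ takes comparable values at two such pairs $(x,r)$ and $(x',r')$.

Call $F\ge0$ \emph{$\rho$-slow} if $F(x)\approx F(x')$ whenever $d(x,x')\le\rho$. For such $F$ and $r\le\rho$,
\begin{equation}\label{slow}
\int F\,d\mu\lesssim r^{-Q}\int FM_r\,dx\lesssim\rho^{-Q}\int FM_\rho\,dx .
\end{equation}
To see this, bound $F$ by its averages over balls of radius $r$, respectively $\rho$, and apply Fubini's theorem. The second step uses $r^{-Q}\int_{B(x,\rho)}k_r(x',w)\,dx'\lesssim k_\rho(x,w)$.

\begin{Lem}\label{sq}
We have $\varepsilon(r)^2\lesssim\mu(\G)$ and $\int_0^R\varepsilon(r)^2\,\frac{dr}r\lesssim\mu(\G)+R\,\eta(\G)$.
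\end{Lem}

\begin{proof}
The first bound holds because $\omega_r\le1$. Since $\omega_r^2\le2\gamma_r^2+2rM_r^\eta/M_r$, we have $\varepsilon(r)^2\lesssim\|\gamma_r\|_r^2+r\eta(\G)$. Now apply Lemma \ref{tech} of the appendix.
\end{proof}

The next lemma says that $\mu$ is nearly invariant in the vertical directions, although the first variation only involves horizontal ones. Call $Z$ \emph{tangential at $(x,r)$} if it is one of the left-invariant fields $\Pi_r(x)X_j$, of degree $1$, or one of the $Z_\alpha$.

\begin{Lem}\label{inv}
Let $Z$ be tangential at $(x,r)$, of degree $\ell$, and let $b$ be $1$ or an entry of $\Pi$. Then
\[
r^\ell\Big|\int b\,Z\varphi\,d\mu\Big|\lesssim\omega_r(x)M_r(x)\qquad\text{for all }\varphi\in\cT_{\ell+1}(x,r).
\]
\end{Lem}

\begin{proof}
The left side is $\lesssim M_r$, so it suffices to bound it by $C(\gamma_rM_r+rM_r^\eta)$. Let $A=\Pi_r(x)$, and first take $b=1$. For $\ell=1$, write $A\nabla\varphi=(A-\Pi)\nabla\varphi+\Pi\nabla\varphi$, and use the definition of $\gamma_r$ and \eqref{FV}.

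For $\ell\ge2$, Lemma \ref{alg} expresses $Z$ as a bounded combination of brackets $[Z',Z'']$ of tangential fields of degrees $1$ and $\ell-1$. We have $r^{\ell-1}Z''\varphi\in C\cT_2$ and $rZ'\varphi\in C\cT_\ell$. So induction applies to both $Z'(Z''\varphi)$ and $Z''(Z'\varphi)$.

Finally, $r^\ell Z\varphi\in C\cT_1$. Hence replacing $b=\Pi_{ij}$ by the constant $A_{ij}$ costs at most $C\gamma_rM_r$.
\end{proof}

For $\tau\ge1$ put
\[
w_{r,\tau}=\tau^{-p}\,\omega_{\tau r}M_{\tau r}/M_r .
\]
Since $M_{\tau r}\le\tau^pM_r$,
\begin{equation}\label{w}
\|w_{r,\tau}\|_r\le\tau^{(Q-p)/2}\varepsilon(\tau r)=\tau^{-s-1}\varepsilon(\tau r).
\end{equation}

\begin{Cor}\label{conv}
Let $Z$ be tangential at $(x,r)$, of degree $\ell$, and let $K\in C_c^\infty(\G)$. Then at the point $x$,
\begin{align}
r^\ell\,\big|Z\big(K_r*(\Pi_{ij}\mu)\big)\big|&\le C_K\,\omega_rM_r,\label{Zh}\\
r^\ell\,|Zu_r|&\lesssim\Big(\omega_r+\int_1^\infty w_{r,\tau}\,\frac{d\tau}\tau\Big)M_r.\label{Zu}
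\end{align}
\end{Cor}

\begin{proof}
The first estimate follows from \eqref{LR} and Lemma \ref{inv}. For the second, \eqref{LR} gives
\[
Z^R\Psi=Z\Psi+\int_1^\infty\tau^{-p-\ell}\sum_\alpha\big(Z_\alpha(q_\alpha\psi)\big)\circ\delta_{1/\tau}\,\frac{d\tau}\tau .
\]
Apply Lemma \ref{inv} at scale $r$ to the first term, and at scale $\tau r$ to the integrand.
\end{proof}

\section{The monotonicity formula}

By \eqref{Zh} we have $|e_\rho|\lesssim\omega_\rho M_\rho$, which cannot be summed over the scales. The following lemma gains a second factor of $\omega$ on average.

\begin{Lem}\label{quad}
For $r>0$ and $\lambda\ge1$,
\[
\lambda^{-p}\Big|\int\frac{e_{\lambda r}}{u_r}\,d\mu\Big|\lesssim\frac{\varepsilon(\lambda r)}\lambda\Big(\varepsilon(r)+\varepsilon(\lambda r)+\int_1^\lambda\varepsilon(\tau r)\frac{d\tau}\tau+\int_1^\infty\varepsilon(\tau r)\frac{d\tau}{\tau^2}\Big).
\]
\end{Lem}

\begin{proof}
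Pushing the triple forward by $\delta_{1/\rho}$ and multiplying $\eta$ by $\rho$ preserves admissibility, and carries each of our quantities at scale $r$ to the same quantity at scale $r/\rho$. So we may assume $\lambda r=1$. Write $A=\Pi_1$, $M=M_1$ and $\omega=\omega_1$.

\smallskip
\emph{Step 1: the structure of $e_1$.} We write $F\in\cO(w)$ if $|X_IF|\le C_Iw$ for every word $I$, including the empty one. Let $\cL$ consist of the $Z_\alpha$ and the variable coefficient fields $E_j=\sum_lA_{jl}X_l$. Below, $c$ stands for various smooth functions of $A$.

By \eqref{dPi}, $c\in\cO(1)$ and $X_lc\in\cO(\omega)$. Hence $Lc\in\cO(\omega)$ for $L\in\cL$. For $h$ as in \eqref{err} we claim that
\begin{equation}\label{ai}
h\in\cO(M),\qquad Lh\in\cO(\omega M)\quad\text{for all }L\in\cL .
\end{equation}
Indeed, each $X_Ih$ is a convolution of the same type as $h$, so \eqref{Zh} bounds $LX_Ih$. Each term of $X_ILh-LX_Ih$ either contains a derivative of $A$ or is a bounded multiple of some $Z_\alpha X_Jh$. This proves the claim. It follows that \eqref{ai} also holds with $cX_lh$ in place of $h$.

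Let $\cN$ be the class of finite sums of elements of $\cO(\omega^2M)$ and of terms $LF$ with $L\in\cL$ and $F\in\cO(\omega M)$. We show that $e_1\in\cN$. If $L,L'\in\cL$ and $F$ satisfies \eqref{ai}, then
\begin{align}
c\,LL'h&=L(cL'h)-(Lc)(L'h)\in\cN,\label{R1}\\
F\,LL'A_{jl}&=L(FL'A_{jl})-(LF)(L'A_{jl})\in\cN.\label{R2}
\end{align}
By \eqref{R1}, the first kind of term in \eqref{err} lies in $\cN$. For the second kind we use
\begin{align*}
[E_i,E_j]&=\sum_{a,l}A_{ia}A_{jl}[X_a,X_l]+\sum_l(E_iA_{jl}-E_jA_{il})X_l,\\
[E_j,Z_\beta]&=\sum_lA_{jl}[X_l,Z_\beta]-\sum_l(Z_\beta A_{jl})X_l .
\end{align*}
Together with Lemma \ref{alg}, these give identities of differential operators
\begin{align}
Z_\alpha&=\sum c\,LL'+\sum b_lX_l,\quad b_l\in\cO(\omega),&&\text{for every }\alpha,\label{I1}\\
Z_\alpha&=\sum c\,LL'+\sum c\,(Z_\beta A_{jl})X_l,&&\text{if }\deg\alpha\ge3.\label{I2}
\end{align}
By \eqref{I1} and \eqref{R2}, $F\,Z_\beta A_{jl}\in\cN$ whenever $F$ satisfies \eqref{ai}. By \eqref{I2} and \eqref{R1}, we conclude that for $\deg\alpha\ge3$,
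\[
Z_\alpha h=\sum c\,LL'h+\sum(cX_lh)\,Z_\beta A_{jl}\in\cN .
\]

\smallskip
\emph{Step 2: integration.} Consider the $r$-slow function
\[
\Omega=\omega_r+\omega+\int_1^\lambda\omega_{\tau r}\frac{d\tau}\tau+\int_1^\infty w_{r,\tau}\frac{d\tau}\tau .
\]
By \eqref{dPi},
\begin{equation}\label{freeze}
|A(x')-\Pi_r(x)|\lesssim\Omega(x)\qquad\text{if }d(x,x')\le r .
\end{equation}
We claim that each $e\in\cN$ satisfies
\begin{equation}\label{claim}
\Big|\int\frac e{u_r}\,d\mu\Big|\lesssim r^{-s-Q}\int\omega M\,\Omega\,dx .
\end{equation}
For $e\in\cO(\omega^2M)$ this follows from \eqref{slow}. For $e=LF$ with $F\in\cO(\omega M)$, write
\[
\frac{LF}{u_r}=L\Big(\frac F{u_r}\Big)+\frac{F\,Lu_r}{u_r^2}.
\]
By \eqref{Zu}, \eqref{freeze} and $r|\nabla u_r|\lesssim M_r$, we have $|Lu_r|\lesssim r^{-s}\Omega M_r$. So \eqref{slow} also handles the last term.

For the remaining term, fix $\zeta\in C_c^\infty(B(0,1))$ with $\int\zeta=1$, and put
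\[
\varphi_x(x')=\zeta\big(\delta_{1/r}(x^{-1}x')\big)\frac{F(x')}{u_r(x')},\qquad\text{so that}\qquad\frac F{u_r}=r^{-Q}\int\varphi_x\,dx .
\]
The function $\varphi_x$ is supported in $B(x,r)$ and lies in $C(\omega M/M_r)(x)\,\cT_{s+1}(x,r)$. Lemma \ref{inv} gives
\[
\Big|\int L\varphi_x\,d\mu\Big|\lesssim r^{-s}(\omega M\Omega)(x).
\]
Here, if $L=E_j$, we first replace $L$ by $\Pi_r(x)X_j$ and estimate the difference by \eqref{freeze}. Integrating in $x$ proves \eqref{claim}.

Multiply \eqref{claim} by $\lambda^{-p}$ and recall that $r=1/\lambda$. By the Cauchy--Schwarz inequality and \eqref{w},
\[
\lambda^{-p}\Big|\int\frac{e_1}{u_r}\,d\mu\Big|\lesssim\lambda^s\,r^{-Q}\int w_{r,\lambda}\,\Omega\,M_r\,dx\le\lambda^{-1}\varepsilon(\lambda r)\|\Omega\|_r .
\]
Finally, $\|\omega_{\tau r}\|_r\lesssim\varepsilon(\tau r)$ by \eqref{slow}. With \eqref{w} and Minkowski's inequality, this gives the required bound for $\|\Omega\|_r$.
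\end{proof}

\begin{Thm}\label{mono}
Let $\Theta(x,r)=r^{-D}u_r(x)$. For $0<r_0<R$,
\[
\int\log\frac{\Theta(x,r_0)}{\Theta(x,R)}\,d\mu(x)\le C\big(\mu(\G)+R\,\eta(\G)\big).
\]
\end{Thm}

\begin{proof}
Since $u_r=\int_1^\infty\lambda^{-p}\,\psi_{\lambda r}*\mu\,\frac{d\lambda}\lambda$, Lemma \ref{Mink} gives
\[
r\partial_r\log\Theta(x,r)\ge\int_1^\infty\lambda^{-p}\,\frac{e_{\lambda r}(x)-C\lambda r\,\eta(B(x,\lambda r))}{u_r(x)}\,\frac{d\lambda}\lambda .
\]
We integrate against $d\mu(x)\,dr/r$ over $r_0<r<R$.

A ball of radius $\lambda r$ is covered by $C\lambda^Q$ balls of radius $r$, and on each of these $\int u_r^{-1}d\mu\lesssim1$. Hence
\[
\int\frac{\eta(B(x,\lambda r))}{u_r(x)}\,d\mu(x)\lesssim\lambda^Q\eta(\G).
\]
As $p>Q+1$, the term containing $\eta$ contributes at most $CR\,\eta(\G)$.

Put $S=\mu(\G)+R\,\eta(\G)$. The two bounds of Lemma \ref{sq} give
\[
\int_0^R\varepsilon(\tau r)^2\,\frac{dr}r\lesssim(1+\log\tau)\,S\qquad(\tau\ge1).
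\]
So by Lemma \ref{quad} and the Cauchy--Schwarz inequality,
\[
\int_0^R\lambda^{-p}\Big|\int\frac{e_{\lambda r}}{u_r}\,d\mu\Big|\,\frac{dr}r\lesssim\lambda^{-1}(1+\log\lambda)^2\,S .
\]
This is integrable against $d\lambda/\lambda$ on $(1,\infty)$.
\end{proof}

Theorem \ref{B} follows from Theorem \ref{mono} and Lemma \ref{adm}.

\section{Application: the Sobolev and isoperimetric inequalities}

So far $\mu$ has been an arbitrary measure with controlled first variation. We now use the fact that it comes from an immersion $\iota\colon\Sigma\to\G$.

\begin{Lem}\label{dens}
Let $f$ and $\mu$ be as in Lemma \ref{adm}, with $f$ supported away from $C(\Sigma)$. For a constant $c=c(\G)>0$,
\[
\liminf_{r\to0}\int\log\Theta(x,r)\,d\mu(x)\ge\int_\Sigma f\log(cf)\,d\sigma .
\]
\end{Lem}

\begin{proof}
Cover the support of $f$ by finitely many embedded noncharacteristic patches. Let $\xi$ be in the support, $x=\iota(\xi)$ and $X=\nu(\xi)$. Choose a patch containing a neighborhood of $\xi$ of fixed size, and a defining function $\phi$ for it with $\nabla\phi(x)=X$. Integrating $\nabla\phi$ along horizontal geodesics gives $\phi(xw)=\ip X{z(w)}+o(r)$ for $|w|\le r$, uniformly in $\xi$.

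Thus for small $r$, whenever $|w|<r/2$ and $z(w)\perp X$, the segment $\{xw\exp(\tau X):|\tau|\le r/2\}$ meets the patch inside $B(x,r)$. These $w$ form a set of measure at least $cr^D$ in a hyperplane, and the map $(w,\tau)\mapsto xw\exp(\tau X)$ preserves volume. Since $|\ip XN|\le|N_0|$, the area formula shows that the part of the patch in $B(x,r)$ has perimeter at least $cr^D$.

On that part $f\ge f(\xi)-\Lambda r$, with $\Lambda>0$ depending on $f$ and $\Sigma$. Applying this with the radius $\min\{r,f(\xi)/2\Lambda\}$, we get for small $r$
\[
\Theta(x,r)\ge cf(\xi)\min\Big\{1,\frac{f(\xi)}{2\Lambda r}\Big\}^D .
\]
Since $f|\log f|$ is integrable, dominated convergence finishes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{MS}]
By \eqref{cut}, we may assume that $f\ge0$ is supported away from $C(\Sigma)$ and is not identically zero. We have $\Theta(x,R)\lesssim R^{-D}\mu(\G)$. So Theorem \ref{mono} and Lemma \ref{dens} give, for every $R>0$,
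\[
\frac1{\mu(\G)}\int f\log f\,d\sigma\le\log\big(R^{-D}\mu(\G)\big)+C+C\frac{R\,\eta(\G)}{\mu(\G)} .
\]
This forces $\eta\ne0$. Taking $R=\mu(\G)/\eta(\G)$, we obtain
\begin{equation}\label{LS}
\Big(\int f\,d\sigma\Big)^{D-1}\exp\Big(\frac{\int f\log f\,d\sigma}{\int f\,d\sigma}\Big)\le C\Big(\int\big(|\nabla^\Sigma f|+f|\bH|\big)\,d\sigma\Big)^D .
\end{equation}

The function $J(\tau)=\int_{\{f>\tau\}}|\nabla^\Sigma f|\,d\sigma$ is nonincreasing. Let $0<\tau<\max f$ be a point where it is differentiable, and apply \eqref{LS} to $f_\epsilon=\min\{1,(f-\tau)_+/\epsilon\}$. As $\epsilon\to0$ we have $\int f_\epsilon\log f_\epsilon\,d\sigma\to0$, and therefore
\[
\sigma(\{f>\tau\})^{\frac{D-1}D}\le C\Big(-J'(\tau)+\int_{\{f>\tau\}}|\bH|\,d\sigma\Big).
\]
Integrate in $\tau$. By Minkowski's inequality, the integral of the left side is at least $\|f\|_{L^{D/(D-1)}(\sigma)}$. The integral of the right side is at most the right side of \eqref{MS}.
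\end{proof}

\begin{Cor}
Let $\G$ be hypergenerated and let $E\subset\Sigma$ be a relatively compact domain with $C^1$ boundary, possibly empty. Let $n_0$ be the horizontal projection of the unit conormal of $\partial E$. Then
\[
\sigma(E)^{\frac{Q-2}{Q-1}}\le C\Big(\int_{\partial E}|N_0\wedge n_0|\,dV_{\partial E}+\int_E|\bH|\,d\sigma\Big).
\]
\end{Cor}

\begin{proof}
Approximate the indicator function of $E$ using the Riemannian distance to $\partial E$ in $\Sigma$, and note that $|N_0||\nabla^\Sigma f|=|N_0\wedge\nabla f|$.
\end{proof}

\section{Examples}

\subsection{The algebraic condition}
A nonzero $\vartheta\in V_2^*$ defines a nonzero skew form $\vartheta([\cdot,\cdot])$ on $V_1$. These forms are the skew-symmetric Hessians used in \cite[Appendix A]{HP} to bound the size of the characteristic set. Such a form vanishes on a hyperplane exactly when it has rank two. Hence $\G$ is hypergenerated if and only if all these forms have rank at least four, or equivalently, $\Hn^1$ is not a graded quotient of $\G$.

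This includes $\Hn^n$ for $n\ge2$ and every group of Heisenberg type other than $\Hn^1$. There are examples of every step $s$. One may take the Lie algebra $\mathfrak{su}(3)\otimes\big(\tau\mathbb R[\tau]/(\tau^{s+1})\big)$, since nontrivial coadjoint orbits of $SU(3)$ have dimension four or six.

\subsection{Groups that are not hypergenerated}
We now prove the last assertion of Theorem \ref{A}. Let $W\subset V_1$ be a hyperplane, and let $\vartheta\in V_2^*$ be nonzero and vanish on $[W,W]$. The vertical hyperplane $\Sigma=\{z\in W\}$ has $\bH=0$. On $\Sigma$ we have $X\vartheta(t)=\frac12\vartheta([z,X])=0$ for all $X\in W$, so $\nabla^\Sigma\vartheta(t)=0$.

Choose bump functions $f_0$ on $\Sigma$ and $f_1$ on $\mathbb R$, both equal to $1$ near the origin, and put $f=f_0\cdot f_1(\vartheta(t)/\epsilon)$. As $\epsilon\to0$, the left side of \eqref{MS} has order $\epsilon^{(Q-2)/(Q-1)}$, while the right side is $O(\epsilon)$. So \eqref{MS} fails, and Theorem \ref{A} is proved.

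\subsection{Graphs in the Heisenberg groups}
In $\Hn^n$ we have $Q=2n+2$ and $[X,Y]=\ip{JX}{Y}T$, where $J$ is an orthogonal complex structure on $V_1$ and $T=\partial_t$ is a unit vector. With $a=\ip NT/|N_0|$,
\[
\bH=-H\nu-aJ\nu .
\]
The field $J\nu$ is tangent to $\Sigma$, and the method used for \eqref{div} gives
\[
\dv_\sigma(J\nu)=\frac1{2|\nabla\phi|}\sum_{i,j}\ip{X_i}{JX_j}\,[X_i,X_j]\phi=-na .
\]
On a graph $t=u(z)$ we can choose $N$ so that $a>0$. For $f\ge0$ compactly supported away from $C(\Sigma)$, it follows that
\[
n\int f|a|\,d\sigma=\int\ip{J\nu}{\nabla^\Sigma f}\,d\sigma\le\int|\nabla^\Sigma f|\,d\sigma .
\]
By \eqref{cut}, the resulting inequality holds for every compactly supported Lipschitz $f\geq 0$. Since $|\bH|\le|H|+|a|$, Theorem \ref{C} follows from Theorem \ref{A}.

\appendix

\section{Technical lemma}

This appendix proves the square function estimate used in Lemma \ref{sq}. It uses only that $\Pi$ is bounded.

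\begin{Lem}\label{tech}
$\displaystyle\int_0^\infty\|\gamma_r\|_r^2\,\frac{dr}r\lesssim\mu(\G)$.
\end{Lem}

\begin{proof}
For each $r\in2^{\mathbb Z}$ choose a maximal $r$-separated set $\Gamma_r\subset\G$. By the comparability noted after \eqref{dPi}, it suffices to bound $\sum_r\sum_{x\in\Gamma_r}\gamma_r(x)^2M_r(x)$.

For each pair $(x,r)$ choose $\varphi\in\cT_1(x,r)$ attaining at least half the supremum defining $\gamma_r(x)$. Subtract from it the multiple of $\Psi(\delta_{1/r}(x^{-1}\cdot))$ with the same $\mu$-integral; the coefficient is bounded. The result $\varphi_{x,r}\in C\cT_1(x,r)$ satisfies
\[
\int\varphi_{x,r}\,d\mu=0,\qquad\gamma_r(x)M_r(x)\le2\Big|\int\Pi\,\varphi_{x,r}\,d\mu\Big| .
\]
It is thus enough to prove Bessel's inequality in $L^2(\mu)$, up to a constant, for the family $\varphi_{x,r}/M_r(x)^{1/2}$. Equivalently, we show that its Gram matrix is bounded on $\ell^2$.

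Fix dyadic $r\le\rho$. For $x\in\Gamma_r$ and $x'\in\Gamma_\rho$ put $G(x,x')=\big|\int\varphi_{x,r}\varphi_{x',\rho}\,d\mu\big|$. Since $\varphi_{x,r}$ has mean zero, we may subtract the constant $\varphi_{x',\rho}(x)$ from the second factor. This gives
\[
G(x,x')\lesssim\int k_r(x,w)\min\Big\{1,\frac{d(x,w)}\rho\Big\}\big(k_\rho(x',w)+k_\rho(x',x)\big)\,d\mu(w).
\]
As $\sum_{x'}k_\rho(x',\cdot)\lesssim1$, we have
\[
\sum_{x'\in\Gamma_\rho}G(x,x')\lesssim M_r(x).
\]

To sum over $x$, fix $w$ and note that $\sum_xk_r(x,w)\,d(x,w)\lesssim r$, because $p>Q+1$. So the terms containing $k_\rho(x',w)$ add up to at most $C(r/\rho)k_\rho(x',w)$. The same is true of the terms containing $k_\rho(x',x)$ for which $2d(x,w)\le\rho+d(x',w)$, since then $k_\rho(x',x)\lesssim k_\rho(x',w)$. For the remaining $x$ we have $k_r(x,w)\lesssim(r/\rho)^pk_\rho(x',w)$, while $\sum_xk_\rho(x',x)\lesssim(\rho/r)^Q$. Altogether,
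\[
\sum_{x\in\Gamma_r}G(x,x')\lesssim\frac r\rho\,M_\rho(x').
\]

By Schur's test, the block of the Gram matrix joining the scales $r$ and $\rho$ has norm at most $C(r/\rho)^{1/2}$. These bounds are summable over the dyadic values of $\rho/r$, so the whole matrix is bounded.
\end{proof}

\end{document}
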